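\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\Xo}{X^\times}
\newcommand{\htau}{\hat\tau}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\CL}{CL}
\DeclareMathOperator{\Op}{Op}

\begin{document}
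\title{Conformal limits for Hitchin sections with irregular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gaiotto's conjecture on the conformal limit of the Hitchin section for Higgs
fields with irregular singularities. The result holds for every complex simple group and
every compact Riemann surface, and for poles of any slope, ramified or not, with regular
semisimple leading term. The flat connections converge to opers together with their Stokes
data, and the limit is a polynomial isomorphism from the Hitchin section to a space of
opers. Two features are absent for closed surfaces. The harmonic metrics bubble at the
poles, and the bubbles leave a trace in the limit: the oper differs from the expected one
by terms of order $\hbar^2$, which need not be holomorphic in the irregular type.
\end{abstract}
\maketitle

\section{Introduction}

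The nonabelian Hodge correspondence attaches to a Higgs field $\Phi$ the flat connections
\begin{equation}\label{eq:family}
D_{R,\hbar}=\hbar^{-1}\Phi+D_{h_R}+\hbar R^2\Phi^{*_{h_R}},\qquad R>0,\ \hbar\in\C^*,
\end{equation}
where $h_R$ is the harmonic metric of $R\Phi$ and $D_{h_R}$ is its Chern connection.
Starting from the integral equations of \cite{GMN}, Gaiotto \cite{Ga} conjectured that for
$\Phi$ in the Hitchin section these connections tend to an oper as $R\to0$, and that this
\emph{conformal limit} identifies the Hitchin section with the space of opers.

For closed surfaces the conjecture was proved by Dumitrescu, Fredrickson, Kydonakis, Mazzeo,
Mulase and Neitzke \cite{DFKMMN}. Collier and Wentworth \cite{CW} extended the limit to
Higgs bundles that flow to a stable Hodge bundle, and Collier, Fredrickson and Wentworth
\cite{CFW} allowed simple poles. Later work concerns singular fixed points \cite{Kw} and
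quiver varieties \cite{CD}. In each of these settings, one perturbs a solution at a fixed
point of a $\C^*$-action.

Several basic examples behind the conjecture, such as the Argyres--Douglas theories and pure
gauge theory, have irregular singularities. When the harmonic metric is diagonal, their
conformal limits appear in the physics literature \cite{Ga,LZ}; see also the numerical study
\cite{DN}. We know of no general theorem. The perturbative method does not apply directly,
because scaling $\Phi$ changes the irregular type, and $R\Phi$ is large near the poles
however small $R$ is. This paper proves the conjecture in the irregular case.

\subsection{Irregular conformal limits}
Let $X$ be a compact Riemann surface, $D\subset X$ a nonempty finite set, and
$\Xo=X\setminus D$. Let $G$ be a complex simple group of adjoint type, with invariant
polynomials of degrees $k_1,\dots,k_r$. A tuple $q=(q_1,\dots,q_r)$ of meromorphic
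$k_i$-differentials with poles in $D$ defines a point
\[
\Phi_q=e_-+\sum_i q_ie_i
\]
of the Hitchin section. The notation is recalled in \S\ref{sec:lie}.

\begin{Assumption}
At each $p\in D$, with local coordinate $z$, there are a rational number $m=m_p>0$ and
constants $c_i$, zero unless $mk_i\in\mathbb Z$, such that
\[
q_i=\bigl(c_iz^{-mk_i}+o(|z|^{-mk_i})\bigr)(dz/z)^{k_i}
\]
and $e_-+\sum c_ie_i$ is regular semisimple.
\end{Assumption}

For $G=\mathsf{PSL}(2,\C)$ this only says that the poles have order at least three. We fix
the leading terms and write $\cB$ for the affine space of all $q$ with these leading terms.
No condition is placed on the remaining terms or on the spectral curve. For $q\in\cB$, the
field $R\Phi_q$ has a canonical harmonic metric $h_R$ compatible with the split real form
(\S\ref{sec:max}), so \eqref{eq:family} is defined.

\begin{Theorem}\label{thm:limit}
For every $q\in\cB$ and $\hbar\in\C^*$, the connections $D_{R,\hbar}$ converge as $R\to0$,
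smoothly on compact subsets of $\Xo$, to a $G$-oper $\CL_\hbar(q)$ which is meromorphic on
$X$. The monodromy and the Stokes flags of $D_{R,\hbar}$ converge to those of
$\CL_\hbar(q)$.
\end{Theorem}

In particular, every Fock--Goncharov coordinate that is defined at the limit converges.
The cases $\Xo=\C$ and $\Xo=\C^*$ are included.

\subsection{The limiting oper}
The complete metric of constant curvature on $\Xo$ gives a projective structure. Relative to
it, each oper has a unique normal form $\Op_\hbar(Q)=d+\hbar^{-1}\Phi_Q$, where $Q$ is a
tuple of differentials.

\begin{Theorem}\label{thm:oper}
We have $\CL_\hbar(q)\cong\Op_\hbar(Q)$ with
\begin{equation}\label{eq:Q}
Q_i=q_i+\sum_{0<j<k_i,\ j\ \mathrm{even}}\hbar^jQ_{i,j},\qquad
Q_{i,j}=O\bigl(|z|^{-m(k_i-j)}\bigr)(dz/z)^{k_i}\ \text{ at each pole.}
\end{equation}
For each $\hbar$, the map $q\mapsto Q$ is a polynomial automorphism of $\cB$.
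\end{Theorem}

The bound in \eqref{eq:Q} shows that the eigenvalues of $\Phi_Q$ and $\Phi_q$ have the same
polar parts. So the conformal limit is also an isomorphism when the whole irregular type and
the masses are fixed. For $\mathsf{PSL}(2,\C)$ the sum is empty and $Q=q$. On a closed
surface $Q=q$ for every group \cite{DFKMMN}. This is false in the irregular case.

\begin{Theorem}\label{thm:example}
Let $G=\mathsf{PSL}(3,\C)$, $\Xo=\C$ and $q=(\mu\zeta^4d\zeta^2,\ \zeta^6d\zeta^3)$ with
$\mu$ small. Then
\[
Q=\bigl(\mu\zeta^4d\zeta^2,\ (\zeta^6+\hbar^2\gamma(\mu))\,d\zeta^3\bigr),\qquad
\gamma(\mu)=\gamma_1\bar\mu+O(|\mu|^2),\quad\gamma_1\neq0 .
\]
\end{Theorem}

\begin{Remark}
If $\Xo$ is hyperbolic, simple poles with regular semisimple residue may be present as well
(Proposition \ref{prop:simple}). We do not treat leading terms that fail to be regular
semisimple, or Higgs bundles outside the Hitchin section.
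\end{Remark}

\subsection{Method}
As $R\to0$, a bubble forms at each pole at the scale $|z|=R^{1/m}$. It is a solution with
circle symmetry, of the kind studied in \cite{FN}. Unless $\Xo=\C$, it is joined to the rest
of the surface by a long hyperbolic collar. Gluing for Hitchin's equation along long necks
appears in \cite{Sw}. Here, however, a gluing estimate of the usual kind is not enough. The
error on a collar is a power of $1/\log(1/R)$, while \eqref{eq:family} multiplies components
of the metric by negative powers of $R$.

We therefore treat $q$ and $\bar q$ as independent, as is done for other purposes in
\cite{ES}. We scale them by $s$ and $R^2/s$, where $s$ stays fixed as $R\to0$. The collar
then has bounded length for $z$ and unbounded length for $\bar z$. The main step is a uniform
estimate in this geometry (Lemma \ref{lem:linear}). In the limit the collar becomes a
holomorphic gauge transformation, which carries information from the bubble back to $\Xo$.
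This produces the corrections in \eqref{eq:Q}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} introduces the Higgs bundles and their harmonic metrics. Section
\ref{sec:analysis} contains the analysis and ends with the main estimate. Theorems
\ref{thm:limit} and \ref{thm:oper} are deduced in \S\ref{sec:limits}, and Theorem
\ref{thm:example} is proved in \S\ref{sec:example}.

\section{Hitchin sections and real metrics}\label{sec:prelim}

\subsection{The Hitchin section}\label{sec:lie}
We follow \cite{Hi}. Fix a principal triple in $\g$ with $[H,e_\pm]=\pm e_\pm$ and
$[e_+,e_-]=2H$. Let $\g_d$ be the eigenspaces of $\ad H$; we call $d$ the \emph{degree}. The
centralizer of $e_+$ has a basis $e_i\in\g_{k_i-1}$ with $e_1=e_+$. Choose a compact form
whose adjoint operation $\dagger$ satisfies $e_-^\dagger=e_+$. There is an involution $\iota$
of $\g$, commuting with $\dagger$, with $\iota e_-=-e_-$ and $\iota e_i=-e_i$. Let $\kk$ and
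$\pp$ be its $+1$ and $-1$ eigenspaces, and let $\mathsf K\subset G$ be the connected group
with Lie algebra $\kk$. Then $H\in\kk$ and $\dim\pp-\dim\kk=r$.

Every $x\in e_-+\sum\C e_i$ is regular, and its centralizers in $\pp$ and $\kk$ satisfy
$\dim\pp^x-\dim\kk^x=r$ \cite{KR}. Hence
\begin{equation}\label{eq:gap}
\ad x\text{ is injective on }\kk .
\end{equation}
In particular $\Lambda=\ad e_+\ad e_-$ is positive definite on $\kk$. It commutes with
$\ad H$.

The Hitchin section has adjoint bundle $\g_E=\bigoplus\g_d\otimes K_X^d$, with subbundle
$\kk_E$. A local coordinate $y$ trivializes these bundles. For $s\in\C^*$ put
$s\cdot q=(s^{k_i}q_i)$, so that $\Ad(s^H)(s\Phi_q)=\Phi_{s\cdot q}$.

\subsection{The complexified equation}
A \emph{real metric} is given locally by a function $h$ with values in
$\exp\{f\in\kk:f=f^\dagger\}$. The corresponding adjoint is $x^*=\Ad(h^{-1})x^\dagger$. A
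conformal metric $\varrho|dy|$ defines the real metric $a_\varrho=\varrho^{-2H}$.

Let $\tilde q$ be a tuple of antiholomorphic differentials, and put
$\tilde\Phi_{\tilde q}=e_++\sum\tilde q_ie_i^\dagger$. For $\mathsf K$-valued $h$ consider
\begin{equation}\label{eq:H}
\partial_{\bar y}(h^{-1}\partial_yh)=\bigl[\Phi_q,\Ad(h^{-1})\tilde\Phi_{\tilde q}\bigr].
\end{equation}
If $\tilde q=\bar q$ and $h$ is a real metric, this is Hitchin's equation, and $h$ is called
\emph{harmonic}. For $q=0$, the metric $a_\varrho$ is harmonic exactly when $\varrho|dy|$ has
curvature $-4$. Equation \eqref{eq:H} has the symmetry
\begin{equation}\label{eq:sym}
(q,\tilde q,h)\longmapsto(u\cdot q,\ u^{-1}\cdot\tilde q,\ u^Hhu^{-H}),\qquad u\in\C^* .
\end{equation}
When $\tilde q=\bar q$ it is also invariant under $h\mapsto h^\dagger$.

\subsection{The maximum principle}\label{sec:max}
Let $Y$ be a domain in a compact Riemann surface, possibly with compact smooth boundary. Let
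$g=\varrho|dy|$ be a complete conformal metric on $Y$ with bounded geometry on the universal
cover. H\"older norms are taken on balls of fixed radius in that cover. Suppose that $|q|_g$
is bounded. A real metric $a_\varrho e^f$ is \emph{bounded} if $|f|$ is bounded. By interior
estimates, a bounded harmonic metric has bounded derivatives of all orders away from the
boundary. Put $\Delta=\varrho^{-2}\partial_y\partial_{\bar y}$, and let $\cN(h)$ be
$\varrho^{-2}$ times the left side minus the right side of Hitchin's equation.

The next lemma is a form of Simpson's inequality \cite{Si}, strengthened by \eqref{eq:gap}.

\begin{Lemma}\label{lem:ineq}
Let $h$ and $h'=he^f$ be real metrics, with $h$ bounded. There is $c>0$, depending only on
the bounds for $h$ and $q$, such that where $f\ne0$
\[
\Delta|f|\geq c\min(|f|,1)-|\cN(h)|_h-|\cN(h')|_{h'} .
\]
\end{Lemma}

\begin{proof}
Work at a point where $\varrho=1$. We have
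\[
\cN(h')-\cN(h)=\bar\partial(e^{-f}\partial_he^f)-[\Phi,(e^{-\ad f}-1)\Phi^*].
\]
Pair with $f$ by the Killing form, and use
$(e^{-f}\partial_he^f,f)=\frac12\partial|f|^2$. With subscripts denoting components in the
eigenspaces of $\ad f$, this gives
\[
\tfrac12\Delta|f|^2=\sum_\nu\frac{1-e^{-\nu}}{\nu}|(\partial_hf)_\nu|^2
+\sum_\nu\nu(e^\nu-1)|\Phi_\nu|^2+(\cN(h')-\cN(h),f).
\]
The first sum is at least $|\partial|f||^2$. In the second,
$\nu(e^\nu-1)\geq\nu^2/(1+|\nu|)$. Finally
$\sum\nu^2|\Phi_\nu|^2=|[f,\Phi]|^2\geq c|f|^2$ by \eqref{eq:gap} and compactness.
\end{proof}

\begin{Corollary}\label{cor:max}
Let $h$ be a bounded harmonic metric.
\begin{enumerate}
\item If $he^f$ is another one, then $\sup_Y|f|\leq\sup_{\partial Y}|f|$. In particular $f=0$
if $\partial Y=\emptyset$.
\item The linearization $\cL$ of $\cN$ at $h$ satisfies $\Delta|f|\geq c|f|-|\cL f|$ for
hermitian $f$. The map $f\mapsto(\cL f,f|_{\partial Y})$ is an isomorphism
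$C^{2,\alpha}(Y,\kk_E)\to C^{\alpha}(Y,\kk_E)\oplus C^{2,\alpha}(\partial Y,\kk_E)$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Part (1) follows from the lemma and the Omori--Yau maximum principle. The inequality in (2)
is the linearization of the lemma. It bounds $\sup|f|$ in terms of the data. Solving on an
exhaustion and applying Schauder estimates gives the isomorphism for hermitian sections, and
$\cL$ is complex linear.
\end{proof}

\begin{Proposition}\label{prop:exist}
Suppose that $Y$ has no boundary and has infinite area. Let $h^0$ be a bounded real metric
with $\cN(h^0)\to0$ at infinity. Then there is a unique bounded harmonic metric $h^0e^f$, and
$f\to0$ at infinity.
\end{Proposition}

\begin{proof}
Solve the Dirichlet problem with boundary values $h^0$ on an exhaustion of $Y$
\cite{Do,LM1}. The heat flow used for this preserves real metrics. Since the area is infinite,
there is a smooth compactly supported $\chi$ with $\int\chi=0$ and $\chi>|\cN(h^0)|-c$. Solve
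$\Delta v=-\chi$ on the ambient compact surface, with $v\geq1$. By Lemma \ref{lem:ineq},
$|f|-v$ has no positive interior maximum. So $|f|\leq v$, and a subsequence converges to a
bounded harmonic metric.

Take points going to infinity along which $|f|$ tends to its limit superior $M$. On balls
about them, a limit of $|f|$ has an interior maximum $M$ and satisfies
$\Delta|f|\geq c\min(|f|,1)$. Thus $M=0$. Uniqueness is Corollary \ref{cor:max}.
\end{proof}

Near a pole, $\Phi_q$ is regular semisimple. By \cite{KR} it is locally $\Ad(\kappa)x$, where
$\kappa$ is holomorphic with values in $\mathsf K$ and $x$ lies in a fixed $\dagger$-stable
Cartan subspace of $\pp$. The metric $h_{\rm fl}=(\kappa\kappa^\dagger)^{-1}$ is flat and
makes $\Phi_q$ normal, so it is harmonic. It is single valued, because it minimizes
$|\Phi_q|_h^2$ pointwise, and this function of $h$ is strictly convex by \eqref{eq:gap}. By
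the Assumption, $h_{\rm fl}$ is bounded for $g=|z|^{-m}|dz/z|$.

Proposition \ref{prop:exist} now gives a unique harmonic metric $h(q)$ on $\Xo$ that is
bounded in this sense at each pole. In \eqref{eq:family} we take $h_R=R^Hh(R\cdot q)R^H$.
In type $A$ this is the wild harmonic metric of \cite{BB} that is compatible with the
symmetric pairing, as studied in \cite{LM2}.

\section{Analytic theory}\label{sec:analysis}

Until \S\ref{sec:main} we assume $\Xo\neq\C$. We use three constants. First $L$ is chosen
large, and then $\eps$ and $s_0$ are chosen small.

\subsection{The pieces}\label{sec:pieces}
Write $y=\log z=-\tau+i\theta$. If $\Xo$ is hyperbolic, choose $z$ at each $p\in D$ so that
the complete metric of curvature $-4$ is $|dy|/2\tau$, and set
$(\rho_-,\rho_+)=(0,1/m_p)$. If $\Xo=\C^*$, use the global coordinate $z$ and set
$(\rho_-,\rho_+)=(-1/m_\infty,1/m_0)$. Each such pair will describe one neck. Its two ends
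are attached to \emph{model surfaces} of the following kinds.
\begin{itemize}
\item The \emph{core}, with $\rho=0$, is $\Xo$ with its hyperbolic metric, the differential
$0$ and the harmonic metric $a_\varrho$.
\item The \emph{bubble} of a pole, with $\rho=\pm1/m$, is $\C^*$ with the leading term of $q$.
Give it a rotation invariant metric that equals $|z|^{\mp m}|dy|$ near the pole and
$|dy|/2|\tau|$ near the other end. Apply Proposition \ref{prop:exist}, with
$h^0=h_{\rm fl}$ near the pole and $h^0=a_\varrho$ near the other end, to obtain its harmonic
metric.
\end{itemize}
On a cusp of a model surface put $\htau=|\tau|$. There the model metric is
$a_\varrho e^{b_*}$ with $\varrho=1/2\htau$, and $b_*\to0$ with all derivatives as
$\htau\to\infty$. A \emph{piece} is a model surface with the regions $\htau>L+1$ removed from
its cusps.

On $\g$ use the norm $|x|_L=|\Ad(L^H)x|$. For a function $b=\sum b_le^{il\theta}$ on a
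circle put
\[
\|b\|=\sum_l(1+|l|)^3|b_l|_L .
\]
The norm of $b_*$ on the circles $\htau=L$ and $\htau=L+1$ tends to zero as $L\to\infty$. Let
$\cW$ be the Banach space of $\kk$-valued functions with finite norm on the union of the
circles $\htau=L+1$. An element $b$ stands for the boundary value $a_\varrho e^b$.

Let $W$ act as $d+\rho l$ on the component of degree $d$ and Fourier index $l$. For $|u|=1$,
the operator $u^W$ is the symmetry \eqref{eq:sym} combined with the rotation
$z\mapsto u^\rho z$. Here and below a value of $\log u$ is understood. By uniqueness, these
operators fix the model metrics. So $Wb_*=0$.

For $q\in\cB$, let $q^{[s]}$ denote the pullback of $s\cdot q$ to each piece by
$z\mapsto s^\rho z$. Its difference from the model differential is holomorphic in a root of
$s$ and vanishes at $s=0$. Measure this difference in the sup norm on the pieces enlarged to
$\htau\leq L+2$. The result depends only on $|s|$, so it increases with $|s|$. Let
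$\cB_s\subset\cB$ be the convex set where it is less than $\eps$. These sets increase and
exhaust $\cB$ as $s\to0$.

\begin{Lemma}\label{lem:piece}
There is a ball about $b_*$ in $\cW$ with the following properties. If $b$ lies in it and the
two differentials in \eqref{eq:H} are $\eps$-close to those of the model, then \eqref{eq:H}
has a unique solution on the pieces that is close to the model and has boundary value $b$. It
depends holomorphically on the data, and it is a real metric for real data.

Suppose that $q\in\cB_s$ and that $(\sigma/R)^Wb$ lies in the ball for $R\leq\sigma\leq s$.
Then the solution with data
\[
q^{[\sigma]},\qquad\overline{q^{[R^2/\bar\sigma]}},\qquad(\sigma/R)^Wb
\]
is obtained from the solution at $\sigma=R$ by applying $(\sigma/R)^W$.
\end{Lemma}

\begin{proof}
The first part follows from Corollary \ref{cor:max}(2) and the implicit function theorem. The
norms are invariant under $u^W$ for $|u|=1$. So the displayed data lie in the domain for all
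complex $\sigma$ with $R\leq|\sigma|\leq s$, and the solution is holomorphic in $\log\sigma$.
By uniqueness it is equivariant under rotation of $\sigma$. Its component in the eigenspace
$W=w$ is therefore proportional to $\sigma^w$.
\end{proof}

\subsection{The necks}\label{sec:necks}
Call $(q,R,s)$ \emph{admissible} if
\[
0<R\leq s\leq s_0,\qquad\sqrt R\leq s_0,\qquad q\in\cB_s\cap\cB_{\sqrt R}.
\]
Then $(q,R,\sigma)$ is admissible for all $\sigma\in[R,s]$. Put
$\tau_\pm=\rho_\pm\log(1/R)$ and $\ell=\tau_+-\tau_-$. The \emph{neck} is the cylinder
$\tau_-+L\leq\tau\leq\tau_+-L$. On it, let $\htau$ be the distance from $\tau$ to
$\{\tau_-,\tau_+\}$. After the rescalings $z\mapsto R^\rho z$, the pieces and necks cover
$\Xo$ and overlap where $L\leq\htau\leq L+1$. On the neck we use the collar metric of
curvature $-4$,
\[
\varrho=\frac{\pi}{2\ell\sin(\pi\htau/\ell)},\qquad
\frac1{2\htau}\leq\varrho\leq\frac1{\htau},\qquad|(\log\varrho)'|\leq2\varrho .
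\]
Near the ends, its ratio to the cusp metric tends to $1$ as $R\to0$.

A \emph{profile} is a Lipschitz function $x(\tau)$ with $0\leq x'\leq1$, such that
$x=\tau-\rho_\pm\log(s/R)$ within distance $L+2$ of $\tau_\pm$. The \emph{standard} profile
has $x'=1$ for $\htau\leq\frac12(\rho_+-\rho_-)\log(1/s)$ and $x'=0$ elsewhere. Put
$\tilde x=2\tau-x$ and $\tilde s=R^2/s$. \emph{Twisting} multiplies the component of degree
$d$ and Fourier index $l$ of a function by
\begin{equation}\label{eq:twist}
(s/R)^d\,e^{l(\tau-x(\tau))}.
\end{equation}
It preserves brackets, and near the ends it equals $(s/R)^W$. It turns $-2\partial_{\bar y}$
into the derivation $\cD=\partial_\tau+lx'$, and $-2\partial_y$ into
$\cD-2l=\partial_\tau-l\tilde x'$.

Write $h=a_\varrho e^f$ and $\alpha=a_\varrho^{-1}\partial_ya_\varrho=(\log\varrho)'H$. With
$B=(\partial_{\bar y}e^f)e^{-f}$, we have
\[
\Ad(e^f)\,\partial_{\bar y}(h^{-1}\partial_yh)
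=\partial_{\bar y}\alpha+\partial_yB+[\alpha,B],\qquad
\partial_{\bar y}\alpha=\varrho^2[e_-,e_+].
\]
Put $\beta=-2B$ and twist. Equation \eqref{eq:H} for $(R\cdot q,R\cdot\bar q)$ becomes
\begin{equation}\label{eq:neck}
\cD f=\beta+S_1,\qquad
\bigl(\cD-2l-2(\log\varrho)'\ad H\bigr)\beta=4\varrho^2(\Lambda f+S_2),
\end{equation}
where
\begin{equation}\label{eq:S}
S_1=\Bigl(\frac{\ad f}{e^{\ad f}-1}-1\Bigr)\beta,\qquad
S_2=\bigl[e^{\ad f}(e_-+\varphi),\,e_++\psi\bigr]-[e_-,e_+]-\Lambda f .
\end{equation}
If $q_i=\sum_lq_{i,l}z^l(dz/z)^{k_i}$, then
\begin{equation}\label{eq:phipsi}
\varphi=\sum_{i,l}s^{k_i}q_{i,l}\,e^{-lx+\sqrt{-1}\,l\theta}e_i,\qquad
\psi=\sum_{i,l}\tilde s^{k_i}\bar q_{i,l}\,\varrho^{-2k_i}
e^{-l\tilde x-\sqrt{-1}\,l\theta}e_i^\dagger .
\end{equation}

We also need two kinds of \emph{limit neck}. Each consists of two half cylinders
$\htau\geq L$ with $\varrho=1/2\htau$. Its coefficients are the local limits of those above,
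for standard profiles.
\begin{itemize}
\item[(I)] Let $R\to0$ with $q$ and $s$ fixed. Then $x'=0$ for large $\htau$. We require that,
for $l\neq0$, the coefficient $f_l$ has the same limit at infinity on both halves.
\item[(II)] Let $\eps,s_0\to0$. Then $x'=1$, and $\varphi,\psi$ are those of the models. The
two halves are independent.
\end{itemize}

For a small $\delta>0$, fixed below, put $\varpi=(\htau/L)^\delta$ and
\[
\|\beta\|_1=\sum_l(1+|l|)^3\int\varpi\,|\beta_l|_L\,d\tau,\qquad
\|f\|=\sum_l(1+|l|)^3\sup|f_l|_L+\|\cD f\|_1 .
\]
Then $\|[f_1,f_2]\|\leq C\|f_1\|\|f_2\|$ and $\|[f,\beta]\|_1\leq C\|f\|\|\beta\|_1$, where
$C$ depends only on $G$.

\begin{Lemma}\label{lem:linear}
Let $L$ be large. Regard \eqref{eq:neck} as a linear system with given $S_1$, $S_2$ and given
boundary values $b$ for $f$. On any neck or limit neck it has a unique solution of finite
norm, and
\[
\|f\|+\|\beta\|_1\leq C\bigl(\|b\|+\|S_1\|_1+\|S_2\|\bigr).
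\]
The constant depends only on $G$.
\end{Lemma}

\begin{proof}
We treat each Fourier index separately. Let $\tau_1<\tau_2$ be the ends of the neck.

Let $l>0$; the case $l<0$ is symmetric. We have $(\log\varrho)'=O(1/L)$ and
$\int\varpi\varrho^2=O(1/L)$. So the terms containing $\ad H$ and $\Lambda$ are small
perturbations, and it suffices to solve
\[
f'+lx'f=\beta+S_1,\qquad\beta'-l\tilde x'\beta=S
\]
with $S\in L^1(\varpi\,d\tau)$. The general solution is
\begin{align*}
\beta(\tau)&=\gamma\,l\,e^{-l(\tilde x(\tau_2)-\tilde x(\tau))}
-\int_\tau^{\tau_2}e^{-l(\tilde x(\sigma)-\tilde x(\tau))}S(\sigma)\,d\sigma,\\
f(\tau)&=e^{-l(x(\tau)-x(\tau_1))}f(\tau_1)
+\int_{\tau_1}^\tau e^{-l(x(\tau)-x(\sigma))}(\beta+S_1)(\sigma)\,d\sigma .
\end{align*}
Since $\tilde x'\geq1$ and $|(\log\varpi)'|\leq\frac12$, we get
$\int\varpi|\beta|\leq C(|\gamma|+\int\varpi|S|)$. Since $x'\geq0$, we get
$\sup|f|\leq|f(\tau_1)|+\int|\beta+S_1|$. Since $x+\tilde x=2\tau$, the coefficient of
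$\gamma$ in $f(\tau_2)$ is $\frac12(1-e^{-2l(\tau_2-\tau_1)})$. So the second boundary
condition determines $\gamma$, with the required bound.

On a limit neck use the same formulas on each half. The homogeneous solution for $\beta$ is
integrable only on the right half. On that half, $f$ is integrated from infinity. Its initial
value is given by the matching condition in case (I). In case (II) the homogeneous solution
for $f$ is unbounded there and does not occur.

Now let $l=0$. Restrict to a joint eigenspace $\Lambda=\nu>0$, $\ad H=d$. With
$F=f+S_2/\nu$ and $S=S_1+S_2'/\nu$, the system is
\[
F'=\beta+S,\qquad\beta'-2d(\log\varrho)'\beta=4\nu\varrho^2F .
\]
In the arc length $du=\varrho\,d\tau$, the homogeneous equation is $F_{uu}+jF_u=4\nu F$ with
$|j|\leq2|1-2d|$. Let $F_1$ be a positive solution vanishing at $\tau_1$. The function
$v=(F_1)_u/F_1$ starts at $+\infty$ and satisfies $v_u=4\nu-jv-v^2$. Hence $v\geq\delta_0$,
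where $\delta_0>0$ depends only on $G$. In the same way, a positive solution $F_2$ vanishing
at $\tau_2$ decreases at rate at least $\delta_0$.

If $S$ is a unit mass at $\sigma$ and $F$ has zero boundary values, the solution is
\[
F=-A\,F_1/F_1(\sigma)\ \text{ for }\tau<\sigma,\qquad
F=(1-A)\,F_2/F_2(\sigma)\ \text{ for }\tau>\sigma .
\]
Here $A\in[0,1]$ is determined by the continuity of $\beta$. So $-\beta\,d\tau$ is a
probability measure, and its mass beyond arc length $n$ from $\sigma$ is at most
$e^{-\delta_0n}$. Also $|d\log\varpi/du|\leq2\delta$. Choose
$\delta<\min(\frac12,\delta_0/4)$. Then $\int\varpi|\beta|\leq C\varpi(\sigma)$. Integrating
over $\sigma$ gives the estimate for general $S$. Boundary values are produced by multiples of
$F_1$ and $F_2$, which satisfy the same bound. On a half cylinder, replace the solution
vanishing at the missing end by the decaying solution. The other one has infinite norm.
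\end{proof}

\begin{Proposition}\label{prop:neck}
For admissible triples, any profile, and boundary values near those of the models, the
nonlinear system \eqref{eq:neck}, \eqref{eq:S} has a unique solution in a fixed small ball.
The same holds on limit necks. The solution is holomorphic in $\varphi$ and in the boundary
values. It satisfies uniform interior $C^\infty$ bounds on any region where $x'=1$. Moreover:
\begin{enumerate}
\item Solutions for different $s$ and $x$ correspond under twisting whenever their boundary
values do.
\item If $s=R$ and the boundary values are real, then $a_\varrho e^f$ is a real metric.
\item Along the limits {\rm(I)} and {\rm(II)}, with convergent boundary values, the solutions
converge locally uniformly to the solution on the limit neck. In case {\rm(I)}, at points with
$\htau\to\infty$, each $f_l$ tends to the value at infinity of its limit.
\end{enumerate}
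\end{Proposition}

\begin{proof}
We first show that $\|L\varphi\|+\|L^{-1}\psi\|$ is small. The leading terms of $q$
contribute $O(L^Ne^{-L})$ for some $N$. For the other terms, apply Cauchy's estimate on the
circle $\htau=L-1$, in the left piece if $l\geq0$ and in the right piece if $l<0$. As
$x'\geq0$, this gives
\[
s^{k_i}|q_{i,l}|e^{-lx}\leq C_L\,\eps\,e^{-|l|}.
\]
As $q\in\cB_{\tilde s}$ and $\tilde x'\geq1$, it also gives
\[
\tilde s^{k_i}|q_{i,l}|e^{-l\tilde x}\leq C_L\,\eps\,e^{-|l|(\htau-L+1)}.
\]
For $l\neq0$ this decay absorbs the powers of $\varrho^{-1}$ and $\varpi$. For $l=0$ we use
$q\in\cB_{\sqrt R}$, which gives $\tilde s^{k_i}|q_{i,0}|\leq C_L\eps R^{k_i/2}$. This absorbs
any power of $\ell$. Finally $\cD\varphi=0$, and $\cD$ multiplies each term of $\psi$ by a
function of size $O(1+|l|)$.

The bracket in $S_2$ is unchanged if its first entry is multiplied by $L$ and its second by
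$L^{-1}$. The norms $|Le_-|_L$ and $|L^{-1}e_+|_L$ do not depend on $L$. So on a small ball
$S_1$ and $S_2$ are holomorphic, and uniformly in $L$
\[
\|S_1\|_1\leq C\|f\|\|\beta\|_1,\qquad
\|S_2\|\leq C\bigl(\|f\|^2+\|L\varphi\|+\|L^{-1}\psi\|\bigr).
\]
The model boundary values are small for large $L$. By Lemma \ref{lem:linear}, Picard
iteration converges to a unique small solution, which is holomorphic in the data.

The second equation in \eqref{eq:neck} bounds $\sum(1+|l|)^2\sup|\beta_l|$. So $f$ is
uniformly Lipschitz. Where $x'=1$, the system is the elliptic equation \eqref{eq:H}, and the
interior bounds follow.

(1) The linear problem has a unique solution in each Fourier mode. So the Picard iterates
correspond under twisting.

(2) Here $x=\tau$, so $|l|\int|f_l|\leq2\sup|f_l|+\int|\cD f_l|$. Hence, on a given neck, the
adjoint $f\mapsto f^*$ for $a_\varrho$ is a bounded operator. Multiply $q$ and the boundary
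values of $f$ by $t\in[0,1]$. The solution $f(t)$ is real analytic in $t$. For small $t$, the
function $f(t)^*$ is also a small solution, so $f(t)^*=f(t)$. By analyticity this holds at
$t=1$.

(3) After passing to a subsequence, each $f_l$ converges locally uniformly and each $\beta_l$
converges in $L^1_{\rm loc}$. The weights $(1+|l|)^3$ let us pass to the limit in the
nonlinear terms, and the limit lies in the same ball. In case (I), for large $M$, the
variation of $f_l$ over $\{\htau\geq M\}$ is at most $C(M/L)^{-\delta}$. This gives the
matching condition and the last assertion. Uniqueness on the limit neck identifies the limit.
\end{proof}

\subsection{Gluing}
We use Schwarz's alternating method. Let $(q,R,s)$ be admissible and let $b\in\cW$ be close to
$b_*$. Solve \eqref{eq:H} on the pieces with data $(q^{[s]},\overline{q^{[\tilde s]}},b)$.
Use the values of $h$ on $\htau=L$ as boundary values on the necks. Let $\cT(b)\in\cW$
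represent the value of the neck solutions on $\htau=L+1$. This is a bounded holomorphic map on
a fixed ball about $b_*$. Define $\cT_*$ in the same way, using the model differentials and
necks of type (II).

\begin{Proposition}\label{prop:glue}
For small $\eps$ and $s_0$, the maps $\cT$ are uniform contractions of a fixed neighborhood of
$b_*$, in an equivalent norm. The fixed points tend to $b_*$ as $\eps,s_0\to0$. The solutions
given by the fixed point are obtained from $h(R\cdot q)$ by applying $(s/R)^W$ on the pieces
and twisting on the necks.
\end{Proposition}

\begin{proof}
By interior estimates, the values of the piece solutions on $\htau=L$ lie in a compact set. So
Proposition \ref{prop:neck}(3) shows that $\cT\to\cT_*$ uniformly as $\eps,s_0\to0$. The
derivatives converge on a smaller ball. For the first two assertions it therefore suffices to
show that $\cT_*(b_*)=b_*$ and that $d\cT_*(b_*)$ has spectral radius less than one. We
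compute $\cT_*$ as the limit with $q$ fixed and $s=R\to0$. By Proposition
\ref{prop:neck}(2), real boundary values then give harmonic metrics.

Take the boundary values of the models. On the neck, $|R\cdot q|_g$ and hence
$\cN(a_\varrho)$ are small. By Lemma \ref{lem:ineq} the neck solutions stay within distance
one of $a_\varrho$. Their limit on each half cylinder is a bounded harmonic metric with the
boundary values of the model. By Corollary \ref{cor:max}(1) it is the model. Thus
$\cT_*(b_*)=b_*$.

Measure a hermitian variation by $\sup|h^{-1}\dot h|_h$. By Corollary \ref{cor:max}(2), the
neck step does not increase this quantity, and this persists in the limit. The piece step
multiplies it by at most some $\kappa<1$, because $\Delta|f|\geq c|f|$ and the circles
$\htau=L$ are interior to the pieces. The linearized piece step is also bounded from the sup
norm to every $C^k$ norm. Split a general variation into hermitian and antihermitian parts. We
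obtain $\|d\cT_*(b_*)^n\|\leq C\kappa^n$ on $\cW$, as required.

For $\sigma\in[R,s]$, let $b_n(\sigma)$ be the iterates of $b_*$ under the map for
$(q,R,\sigma)$. Since $Wb_*=0$, Lemma \ref{lem:piece} and Proposition \ref{prop:neck}(1) give
$b_n(\sigma)=(\sigma/R)^Wb_n(R)$ by induction. The same relation then holds for the fixed
points and for the solutions. So it remains to consider $s=R$. In that case all iterates are
real. The harmonic metrics on a piece and an adjacent neck agree on both boundary circles of
their overlap, so they agree on the overlap. They glue to a harmonic metric on $\Xo$ that is
bounded at the poles. This metric is $h(R\cdot q)$.
\end{proof}

\subsection{The main estimate}\label{sec:main}
We now allow $\Xo=\C$, with coordinate $\zeta=1/z$. In that case $m\geq1$, there is no neck,
and the only piece is the plane with coordinate $w=s^{1/m}\zeta$. It carries the leading term
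of $q$ and the metric $(1+|w|^2)^{(m-1)/2}|dw|$. The definition of $\cB_s$ and Lemma
\ref{lem:piece} apply, with no boundary values.

Let $\nabla_0$ be the connection on $\g_E$ induced by the hyperbolic metric, by $|dz/z|$ or by
$|d\zeta|$, according to the type of $\Xo$. Write
\[
D_{R,\hbar}=\nabla_0+\hbar^{-1}\Phi_q+A+\hbar\Psi ,
\]
where $A$ has type $(1,0)$ and $\Psi$ has type $(0,1)$. Neither depends on $\hbar$. Put
\[
A^s=\Ad(s^H)A,\qquad\Psi^s=s^{-1}\Ad(s^H)\Psi,\qquad
h^s=(s/R)^Hh(R\cdot q)(s/R)^{-H}.
\]
Then
\begin{equation}\label{eq:As}
\nabla_0+A^s=d+(h^s)^{-1}\partial h^s,\qquad
\Psi^s=\Ad(h^s)^{-1}\tilde\Phi_{\tilde s\cdot\bar q}.
\end{equation}
Let $\Omega_s$ be the complement of the discs $|z|<C_0s^{1/m}$ about the poles, where $C_0$ is
a large constant. If $\Xo\neq\C$, let $g_s$ be a fixed metric that equals $|dz/z|$ near the
poles. If $\Xo=\C$, let $g_s=s^{1/m}|d\zeta|$.

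\begin{Theorem}\label{thm:estimate}
For admissible $(q,R,s)$, the forms $A^s$ and $\Psi^s$ and all their derivatives are uniformly
bounded on $\Omega_s$ with respect to $g_s$. For fixed $s$ and $q\in\cB_s$ they converge on
$\Omega_s$ as $R\to0$, and the limits are holomorphic in $q$.
\end{Theorem}

\begin{proof}
Suppose $\Xo\neq\C$, and take $C_0=e^{L+3}$. On the core, $h^s$ is the piece solution of
Proposition \ref{prop:glue}. Near a point of $\Omega_s$ in a neck, we can choose a profile with
$x=\tau$ within distance one of that point. Twisting is then conjugation by $(s/R)^H$ there,
so $h^s=a_\varrho e^f$, where $f$ is the neck solution. The bounds follow from \eqref{eq:As},
Lemma \ref{lem:piece} and Proposition \ref{prop:neck}.

Let $R\to0$. Then $\tilde s\to0$, so the antiholomorphic data tend to those of the models. The
contractions $\cT$ converge to the one defined by necks of type (I). Hence the fixed points
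converge, and so do the solutions on the pieces. The limit problem involves $q$ only through
$q^{[s]}$ and $\varphi$, so its solution is holomorphic in $q$.

On a neck, the Fourier coefficients of $\log(a_\varrho^{-1}h^s)$ are $e^{-l(\tau-x)}f_l$,
where now $x$ is the standard profile. On $\Omega_s$ this profile does not depend on $R$ once
$R$ is small. In the hyperbolic case $\htau$ is bounded on $\Omega_s$, and for $\C^*$ it tends
to infinity. In both cases the coefficients converge, by Proposition \ref{prop:neck}(3).
Together with the bounds, this gives smooth convergence.

Now let $\Xo=\C$. The solutions in Lemma \ref{lem:piece} are real analytic near $w=0$, with a
uniform radius of convergence \cite{Mo}. So $h^{-1}\partial_wh$ and $\Ad(h^{-1})\tilde\Phi$
extend to bounded holomorphic functions of the two differentials and of independent variables
$|w|,|\tilde w|<2/C_0$. Evaluate them at
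\[
q^{[\sigma]},\qquad\overline{q^{[R^2/\bar\sigma]}},\qquad
w=\sigma^{1/m}\zeta,\qquad\tilde w=(R^2/\sigma)^{1/m}\bar\zeta ,
\]
and pull back as tensors. For $|\sigma|=R$ the circle symmetry shows that the results are
$A^\sigma$ and $\Psi^\sigma$. By analytic continuation in $\log\sigma$, this holds at
$\sigma=s$ for $\zeta\in\Omega_s$. All the assertions follow.
\end{proof}

\section{Conformal limits}\label{sec:limits}

\subsection{Existence of the limit}\label{sec:existence}
Fix $q\in\cB$. It lies in $\cB_s$ for all small $s$, and the sets $\Omega_s$ exhaust $\Xo$. By
Theorem \ref{thm:estimate}, $D_{R,\hbar}$ converges on $\Xo$ to a flat connection
\[
\CL_\hbar(q)=\nabla_0+\hbar^{-1}\Phi_q+A+\hbar\Psi .
\]
The components of degree $d$ of the limits satisfy $s^d|A_d|_{g_s}\leq C$ and
$s^{d-1}|\Psi_d|_{g_s}\leq C$ on $\Omega_s$. Letting $s\to0$ gives
\begin{equation}\label{eq:triangular}
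A_d=0\ \text{ for }d<0,\qquad\Psi_d=0\ \text{ for }d\leq0 .
\end{equation}
For $\Xo=\C$, the norms contain an extra factor $s^{-(d+1)/m}$. Since $m\geq1$, the conclusion
is the same, and in addition $A_0=0$. By \eqref{eq:triangular}, the Borel reduction
$\bigoplus_{d\geq0}\g_d$ is holomorphic for the limit. Modulo this reduction the connection is
$\hbar^{-1}e_-$. So the limit is an oper \cite{BD}.

We will also use that $A_0$ vanishes on an open set in the other two cases. Note that
$A_0=A_0^s$. In the hyperbolic case the fixed points tend to $b_*$ as $s\to0$, so $A^s\to0$ on
the core piece. Thus $A_0=0$ there. For $\C^*$, the proof of Theorem \ref{thm:estimate} shows
that $A=e^{-f}\partial e^f$, where $f$ is holomorphic and $\Ad(s^H)f$ is uniformly bounded on
$\Omega_s$. So $f_d=0$ for $d<0$, and $f_0$ is constant by Liouville's theorem. Thus
$A_0=\partial f_0=0$.

\subsection{Stokes data}
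Fix $p\in D$ and a ray $\arg z=\theta$. Put
\[
M=\hbar^{-1}\ad\Bigl(e_-+\sum_ic_ie^{-\sqrt{-1}\,mk_i\theta}e_i\Bigr).
\]
Suppose that no nonzero eigenvalue of $M$ is purely imaginary. This excludes finitely many
rays. The \emph{Stokes flag} of the ray is the space of flat sections of $\g_E$ that are
$O(\exp(-\kappa|z|^{-m}))$ along it, for a small fixed $\kappa>0$.

After the gauge transformation $e^{-m\tau H}$, flat sections of $D_{R,\hbar}$ along the ray
satisfy
\[
d\xi/d\tau=e^{m\tau}\bigl(M+E_R(\tau)\bigr)\xi .
\]
We claim that $E_R(\tau)\to0$ as $\tau\to\infty$ and $R\to0$ independently. The lower order
terms of $q$ and the derivative of the gauge transformation contribute $o(1)$ as
$\tau\to\infty$. Where $|z|\geq C_0R^{1/m}$, apply Theorem \ref{thm:estimate} with
$C_0s^{1/m}=|z|$. It shows that $A$ and $\Psi$ contribute $O(e^{-m\tau})$. Where
$|z|\leq C_0R^{1/m}$, the metric $h(R\cdot q)$ and its derivatives are uniformly bounded for
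the conformal metric $Re^{m\tau}|dy|$. There $A$ and $\Psi$ contribute $O(R)$. This proves the
claim.

In the time variable $e^{m\tau}/m$, the equation is thus a uniformly small perturbation of
$\xi'=M\xi$ on a fixed half line, and $E_R$ converges locally uniformly as $R\to0$. The Stokes
flag is the stable subspace of the perturbation of the hyperbolic matrix $M+m\kappa$. It is
found by a uniform contraction \cite[Lecture 4]{Co}, so it converges to the Stokes flag of the
limit. The monodromy converges by \S\ref{sec:existence}. Meromorphy is proved next, and this
completes the proof of Theorem \ref{thm:limit}.

\subsection{Proof of Theorem \ref{thm:oper}}
Work in a projective coordinate $y$. Near a pole we may use $y=\log z$, or $y=\zeta$ if
$\Xo=\C$. Let $\mathsf A$ be the connection form of $\nabla_0+A$. By Drinfeld--Sokolov
reduction \cite{DS}, a unique smooth unipotent gauge transformation takes
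$\hbar\partial_y+\Phi_q+\hbar\mathsf A$ to the form $\hbar\partial_y+\Phi_Q$. Here
$Q_i=q_i+\sum_{j>0}\hbar^jQ_{i,j}$, and the $Q_{i,j}$ are universal differential polynomials
in $q$ and $\mathsf A$.

The new $(0,1)$-part has positive degree. By flatness, $\ad e_-$ maps its lowest component
into $\sum\C e_i$, which is complementary to the image of $\ad e_-$. So the $(0,1)$-part
vanishes, and $Q$ is holomorphic.

The involution $\iota$ fixes $\mathsf A$ and changes the signs of $\Phi_q$ and $\Phi_Q$. So
$Q$ is even in $\hbar$. Conjugation by $s^H$ gives
\begin{equation}\label{eq:homog}
s^{k_i-j}\,Q_{i,j}(q,\mathsf A)=Q_{i,j}\bigl(s\cdot q,\Ad(s^H)\mathsf A\bigr).
\end{equation}
By \eqref{eq:triangular} the right side is a polynomial in $s$. Hence $j\leq k_i$, and
$Q_{i,k_i}$ depends only on $\mathsf A_0$. Where $A_0=0$, it is a coefficient of the
uniformizing oper, which is zero in a projective coordinate. Being holomorphic, $Q_{i,k_i}$
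vanishes everywhere.

By Theorem \ref{thm:estimate} and \eqref{eq:homog},
\begin{equation}\label{eq:Qbound}
s^{k_i}|Q_{i,j}|_{g_s}\leq Cs^j\quad\text{on }\Omega_s,\ \text{ for }q\in\cB_s .
\end{equation}
Evaluating on $\partial\Omega_s$ for all small $s$ gives \eqref{eq:Q}. In particular
$Q\in\cB$, and the map $F(q)=Q$ is holomorphic.

For a difference $v$ of elements of $\cB$, let $|v|_s$ be the sup norm of $v^{[s]}$ on the
enlarged pieces. Fix $\hbar$. By \eqref{eq:Qbound} and the maximum principle on the discs about
the poles,
\[
|F(q)-q|_s\leq Cs^2\quad\text{on }\cB_s .
\]
Let $\cB_s'$ be defined like $\cB_s$, with $\eps/2$ in place of $\eps$. By Cauchy's estimate,
$F-\mathrm{id}$ has Lipschitz constant $O(s^2)$ on $\cB_s'$. These convex sets exhaust $\cB$,
so $F$ is injective. Given $Q\in\cB$ and small $s$, the map $q\mapsto Q-(F(q)-q)$ is a
contraction of the ball $|q-Q|_s\leq\eps/4$. So $F$ is surjective.

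Finally, for a fixed norm there is $N$ with $s^N|v|\leq|v|_s\leq s^{1/N}|v|$ for small $s$.
Hence $F$ has polynomial growth. It is therefore a bijective polynomial map, and so a
polynomial automorphism. \qed

\subsection{Simple poles}

\begin{Proposition}\label{prop:simple}
If $\Xo$ is hyperbolic, Theorems \ref{thm:limit} and \ref{thm:oper} remain true when $m_p=0$ is
allowed in the Assumption. There are no Stokes flags at such points.
\end{Proposition}

\begin{proof}
At such a point we replace the neck and bubble by the half cylinder $\tau\geq L$. We must
prove the analogue of Proposition \ref{prop:neck} for it.

Put $t=R\tau$ and $\varrho=R\varrho_1(t)$, where $\varrho_1=1/2t$ for $t\leq1$ and $\varrho_1$
is constant for $t\geq2$. In the coordinate $Ry$, this metric and the leading term of
$R\cdot q$ do not depend on $R$. By Proposition \ref{prop:exist}, that leading term has a
bounded harmonic metric $a_\varrho e^{f_1(t)}$ on $t>0$, with $f_1\to0$ as $t\to0$. Let
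$\eta=sL$. Obtain $h^0$ from this metric by cutting off $f_1$, so that it vanishes for
$t\leq\eta$ and is unchanged for $t\geq2\eta$.

Write $h=h^0e^f$, and measure $f$ by the H\"older norms of $\Ad(\omega^H)f$, where $\omega$ is
a smoothing of $\max(1,\eta/t)$. For $t\leq\eta$, the pointwise norm is comparable to
$|\Ad((s/R)^H)f|_L$. There the leading term of $q$ contributes $O(\eta^2)$ to the equation.
The other terms are $O(\eps)$ and decay exponentially in $\tau$. So $\cN(h^0)\to0$ in this
norm as $\eps,s_0\to0$.

On $t\leq\eta$ the linearization is a small perturbation of that of the cusp. By
\eqref{eq:neck}, the cusp operator acts on components as
\[
\tau^2\Bigl(f''+\frac{2d}\tau f'-\Bigl(l^2-\frac{2dl}\tau\Bigr)f\Bigr)-\nu f .
\]
For large $L$ we have $l^2-2dl/\tau\geq0$. The maximum principle for the $L^2$ norm of $f$ on
circles, followed by local elliptic estimates, gives a uniform weighted bound for the Dirichlet
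problem on this region.

To invert the linearization on the whole half cylinder, solve on $t\leq\eta$ and cut off near
$t=\eta$. The error is supported where $\omega$ is bounded. Correct it as in Corollary
\ref{cor:max}(2), whose proof applies because $\cN(h^0)$ is small. The correction is bounded
without weights, and hence with weights by the estimate on $t\leq\eta$.

Picard iteration now gives a unique small solution, holomorphic in the data. The norms and
$h^0$ vary continuously with $s$, so uniqueness gives property (1) along the interval $[R,s]$.
For $s=R$ there is no weight, and uniqueness gives (2). Local limits as $R\to0$ are small
solutions on the cusp, and these are unique by the same estimates. In case (II) the limiting
weight depends on $\lim s/R$, but the Picard iterates do not. This gives (3).

The proofs of Proposition \ref{prop:glue} and Theorem \ref{thm:estimate} now apply. Near $p$
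the bounds hold for $\tau\leq sL/R$, hence everywhere in the limit. For Theorem \ref{thm:oper}
it remains to check that $Q$ and $q$ have the same leading term at $p$.

Let $x$ and $x(\hbar)=x+O(\hbar^2)$ be the residues of $\Phi_q$ and $\Phi_Q$. Since the
harmonic metric is asymptotic to $h_{\rm fl}$, the monodromy of $D_{R,\hbar}$ about $p$ has the
eigenvalues of $\exp(-2\pi i(\hbar^{-1}x-\hbar R^2x^*))$, with $x$ normal. So
$\exp(-2\pi i\,x/\hbar)$ and $\exp(-2\pi i\,x(\hbar)/\hbar)$ have the same eigenvalues for all
$\hbar$. Each root of $x(\hbar)$ is holomorphic near $\hbar=0$, so it equals a root of $x$ plus
a fixed integer multiple of $\hbar$. The integer is zero because $x(\hbar)=x+O(\hbar^2)$. Thus
$x(\hbar)=x$.
\end{proof}

\section{A rank three example}\label{sec:example}

We prove Theorem \ref{thm:example}. Here $m=3$ and $\kk=\kk_{-1}\oplus\C H\oplus\kk_1$, where
$\kk_1$ is spanned by $\xi=[e_2,e_-]$. The tuple $q$ equals its leading term. By the proof of
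Theorem \ref{thm:estimate}, the limit has $\Psi=0$, and $A$ is obtained by setting
$\bar\zeta=0$ in the Taylor series of $h^{-1}\partial h$ for $h=h(q)$. The circle symmetry and
\eqref{eq:triangular} force $A=\gamma\zeta\xi\,d\zeta$ for a constant $\gamma=\gamma(\mu)$. The
gauge transformation $\exp(-\hbar\gamma\zeta e_2)$ removes this term and adds $\hbar^2\gamma$
to the cubic differential. It remains to compute $\gamma$ to first order in $\mu$.

At $\mu=0$, the symmetry \eqref{eq:sym} with $u^3=1$ shows that $h=a_\varrho$. The function
$\varrho$ depends only on $r=|\zeta|$, and $\varrho\asymp r^2$ at infinity. By Corollary
\ref{cor:max}(2), $h$ is real analytic in $\mu$. Its first variation $f$ is bounded and solves
\[
\bar\partial\partial_hf-[\Phi,[\Phi^*,f]]=[\dot\Phi,\Phi^*]+[\Phi,\dot\Phi^*],\qquad
\Phi=e_-+\zeta^6e_2,\quad\dot\Phi=\mu\zeta^4e_+ .
\]
The operator on the left preserves degrees modulo $3$, so it preserves each summand of $\kk$.
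The component $F\xi$ of $f$ therefore satisfies
\[
\partial_{\bar\zeta}\bigl(\varrho^2\partial_\zeta(\varrho^{-2}F)\bigr)-VF
=\bar\mu\,\zeta^2r^8\varrho^{-2},
\]
where $V(r)\geq0$ is the eigenvalue of $\ad\Phi\ad\Phi^*$ on $\xi$. By rotational symmetry,
$F=\bar\mu\varrho^2\zeta^2r^{-4}Y(r)$. The function $Y$ is real and bounded,
$Y=Y_4r^4+O(r^6)$ is analytic at $0$, and
\begin{equation}\label{eq:Y}
(\varrho^2r^{-3}Y')'=4V\varrho^2r^{-3}Y+4r^9\varrho^{-2}.
\end{equation}

Suppose that $Y_4=0$. Comparing lowest order terms in \eqref{eq:Y} shows that $Y$ begins with a
positive multiple of $r^{14}$. So $Y$ and $Y'$ are positive near $0$, and by \eqref{eq:Y} they
remain positive. Then $(\varrho^2r^{-3}Y')'\geq cr^5$ for large $r$, so $Y$ is unbounded. This
is a contradiction, and hence $Y_4\neq0$.

Setting $\bar\zeta=0$ gives $F=\bar\mu\varrho(0)^2Y_4\zeta^2$. Therefore
\[
\gamma(\mu)=2\varrho(0)^2Y_4\,\bar\mu+O(|\mu|^2),
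\]
which proves Theorem \ref{thm:example}. \qed

\begin{thebibliography}{99}
\bibitem{BD} A. Beilinson and V. Drinfeld, \emph{Opers}, arXiv:math/0501398.
\bibitem{BB} O. Biquard and P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos.
Math. 140 (2004).
\bibitem{CD} S. Chatzimarkou and P. Dimakis, \emph{The conformal limit for Nakajima quiver
varieties}, arXiv:2604.17006.
\bibitem{CFW} B. Collier, L. Fredrickson and R. Wentworth, \emph{Conformal limits for parabolic
$\mathsf{SL}(n,\C)$-Higgs bundles}, arXiv:2407.16798.
\bibitem{CW} B. Collier and R. Wentworth, \emph{Conformal limits and the Bia{\l}ynicki-Birula
stratification of the space of $\lambda$-connections}, Adv. Math. 350 (2019).
\bibitem{Co} W. A. Coppel, \emph{Dichotomies in stability theory}, Lecture Notes in Math. 629,
Springer, 1978.
\bibitem{Do} S. K. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom.
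Phys. 8 (1992).
\bibitem{DS} V. Drinfeld and V. Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries
type}, J. Soviet Math. 30 (1985).
\bibitem{DN} D. Dumas and A. Neitzke, \emph{Opers and nonabelian Hodge: numerical studies},
arXiv:2007.00503.
\bibitem{DFKMMN} O. Dumitrescu, L. Fredrickson, G. Kydonakis, R. Mazzeo, M. Mulase and
A. Neitzke, \emph{From the Hitchin section to opers through nonabelian Hodge}, J. Differential
Geom. 117 (2021).
\bibitem{ES} C. El Emam and N. Sagman, \emph{On a Bers theorem for
$\mathsf{SL}(3,\mathbb R)$}, preprint, 2024.
\bibitem{FN} L. Fredrickson and A. Neitzke, \emph{From $S^1$-fixed points to
$\mathcal W$-algebra representations}, arXiv:1709.06142.
\bibitem{Ga} D. Gaiotto, \emph{Opers and TBA}, arXiv:1403.6137.
\bibitem{GMN} D. Gaiotto, G. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the
WKB approximation}, Adv. Math. 234 (2013).
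\bibitem{Hi} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).
\bibitem{KR} B. Kostant and S. Rallis, \emph{Orbits and representations associated with
symmetric spaces}, Amer. J. Math. 93 (1971).
\bibitem{Kw} S. Kwong, \emph{Singular Lagrangians in the Hitchin moduli space and conformal
limits}, arXiv:2504.14472.
\bibitem{LM1} Q. Li and T. Mochizuki, \emph{Complete solutions of Toda equations and cyclic
Higgs bundles over non-compact surfaces}, arXiv:2010.05401.
\bibitem{LM2} Q. Li and T. Mochizuki, \emph{Harmonic metrics of generically regular semisimple
Higgs bundles on noncompact Riemann surfaces}, Tunis. J. Math. 5 (2023).
\bibitem{LZ} S. Lukyanov and A. Zamolodchikov, \emph{Quantum sine(h)-Gordon model and classical
integrable equations}, J. High Energy Phys. 07 (2010).
\bibitem{Mo} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear
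elliptic systems of partial differential equations, I}, Amer. J. Math. 80 (1958).
\bibitem{Si} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills
theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
\bibitem{Sw} J. Swoboda, \emph{Moduli spaces of Higgs bundles on degenerating Riemann surfaces},
Adv. Math. 322 (2017).
\end{thebibliography}
\end{document}
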